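# Hölder continuity, simple spectrum and Poisson statistics for the Anderson model with arbitrary bounded disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Anderson model on $\mathbb Z^d$, in any dimension, with a bounded non-degenerate single-site law such as the Bernoulli law. Near every spectral edge we prove that the Green's function has bounded fractional moments, that the integrated density of states is Hölder continuous, that the spectrum is simple, and that the local eigenvalue statistics are Poisson at almost every energy. The same holds on the whole spectrum at large disorder if the atoms of the law are smaller than a constant depending only on $d$. The main tool is a Wegner estimate that holds conditionally on an arbitrary potential outside a box.

## 1. Introduction

Let
$$(Hu)(x)=-\sum_{y\sim x}u(y)+V_xu(x),\qquad u\in\ell^2(\mathbb Z^d),$$
where the $V_x$ are i.i.d. with a compactly supported law $\mu$ that is not a point mass. The almost sure spectrum is $\Sigma=[-2d,2d]+\operatorname{supp}\mu$. The integrated density of states $N(E)=\mathbb E\langle\delta_0,1_{(-\infty,E]}(H)\delta_0\rangle$ is continuous [CS].

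### Previous results

When $\mu$ has a bounded density, the localized phase is well understood. One has the Wegner estimate [W], fractional moment bounds [AM], simple eigenvalues [S, KM] and Poisson statistics [M]. These proofs average over one or two values of the potential, and they fail when $\mu$ has atoms. For such laws the best results are the following.

* **Dimension one.** Localization and Hölder continuity of $N$ are classical (see [CKM]). Poisson statistics were proved by Bourgain [B] for special Bernoulli couplings, and by Han [H] in general.
* **Bottom of the spectrum.** After the continuum work [BK, GK], localization was proved by Ding and Smart for $d=2$ [DS], by Li and Zhang for $d=3$ [LZ], and by Li, Liu and Zhang for all $d$ [LLZ].
* **Large disorder.** Imbrie [I] proved localization at all energies for the uniform law on sufficiently many equally spaced points. He bounded both the density of states in a window of width $\delta$ and the probability of a level spacing below $\delta$ by a fixed power of $1/|\log\delta|$. Li [L] proved localization for the symmetric Bernoulli law in $d=2$, away from finitely many energies.

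To my knowledge, for $d\ge2$ only logarithmic moduli of continuity for $N$ were known for laws with atoms. Neither fractional moment bounds nor Poisson statistics were known for any such law.

### New results

Let $|x|$ be the sup norm, and let $H_L$ be the operator on the torus $(\mathbb Z/L\mathbb Z)^d$.

**Theorem 1.** *Let $d\ge1$, and let $I$ be a compact interval of one of the following kinds. In (b) and (c), $V_x=\lambda v_x$, where the $v_x$ have a fixed non-degenerate law $\mu_0$ on $[-1,1]$ and $\lambda\ge\lambda_0(d,\mu_0)$.*

* **(a)** *The law $\mu$ is arbitrary, and $I\subset\Sigma$ is a sufficiently short interval ending at any given edge of $\Sigma$. Edges of internal gaps are allowed.*
* **(b)** *Every atom of $\mu_0$ has mass at most $p_0(d)$, a positive constant, and $I=[-\lambda-2d,\lambda+2d]\supset\Sigma$.*
* **(c)** *The law $\mu_0$ has finite support, and $a$ is an atom whose mass is below the site percolation threshold of $\mathbb Z^d$. The interval $I\subset\lambda a+[-2d,2d]$ has distance at least $\lambda^{-1/2}$ from $\lambda a+F$, where $F$ is a finite set depending only on $d$ and $\mu_0$.*

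*Then there is $s\in(0,1)$ such that the following hold for every $\zeta\in(0,1)$.*

1. **Fractional moments.** *For all $E\in I$, $0<\eta\le1$ and $x,y\in\mathbb Z^d$,*
$$\mathbb E\,|\langle\delta_x,(H-E-i\eta)^{-1}\delta_y\rangle|^s\le C_\zeta e^{-|x-y|^\zeta}.$$
2. **Hölder continuity.** *For all $E,E'\in I$, $|N(E)-N(E')|\le C|E-E'|^s$.*
3. **Localization and simplicity.** *Almost surely the spectrum in $I$ is pure point and simple, with exponentially decaying eigenfunctions. Moreover*
$$\mathbb E\sup_{|f|\le1}|\langle\delta_x,f(H)1_I(H)\delta_y\rangle|\le C_\zeta e^{-|x-y|^\zeta}.$$
4. **Poisson statistics.** *For $dN$-almost every $E_0\in I$, the points $L^d(N(E_j)-N(E_0))$, where $E_j$ are the eigenvalues of $H_L$, converge in law as $L\to\infty$ to the Poisson process of intensity one.*

Case (b) contains Imbrie's model, as well as every non-atomic $\mu_0$, with no modulus of continuity assumed. Case (c) contains the symmetric Bernoulli law in $d=2$.

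Simplicity comes from a general fact that needs no assumption on the energy or the disorder.

**Theorem 2.** *Almost surely, every eigenvalue of $H$ of finite multiplicity is simple.*

We do not prove Poisson statistics at every energy. We also do not treat the exceptional windows in (c), so localization at all energies for the strongly disordered planar Bernoulli model is not settled here.

### Method

Section 3 shows that a random region in which solutions decay screens its interior from any exterior: on average, each shell removes a fixed fraction of the resonant modes. The idea of following a decreasing count of resonances through shells is due to Imbrie [I]; see also [LSZ]. There, one mode is removed each time the length scale is multiplied by a constant. The faster removal proved here gives a conditional Wegner estimate and a short multiscale analysis in the style of [FS]. The only unique continuation we use is the elementary cone property [CS, LZ].

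Section 5 upgrades the conditional estimate to a power law, by comparing operators with different sets of absorbing sites. Section 7 proves Theorem 2 by double counting. Section 8 derives Poisson statistics without a Minami estimate, using independent boxes as in [M] and unfolding as in [GKl].

## 2. Absorbing sites and a criterion

Write $\Lambda_r(X)$ for the set of sites within distance $r$ of $X$, and $\Lambda_r=\Lambda_r(0)$. Write $\|u\|_X$ for the $\ell^2(X)$ norm. Potentials always take values in $\operatorname{supp}\mu$.

Fix a compact interval $I$. Throughout, $z=E+i\eta$ with $E\in I$ and $0<\eta\le1$. Fix $b\ge10d$ and $\rho\in(0,1)$ such that
$$|V_x-z|\le b,\qquad \mathbb P(|V_x-V_y|\ge1/b)\ge\rho\quad(x\ne y).$$

For $A\subset\mathbb Z^d$, let $K^A$ be $H-z$ with the diagonal entry at each site of $A$ replaced by $-ib$. We call the sites of $A$ *absorbing*. Put
$$G^A=(K^A)^{-1},\qquad g^A(X)=\max_{x,y\in X}|G^A(x,y)|.$$
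We omit $A$ when it is fixed. The matrix $G^A$ equals its transpose and does not depend on $V|_A$. Since $-\operatorname{Im}K^A=\eta1_{A^c}+b1_A$,
$$\|G^A\|\le1/\eta,\qquad \operatorname{Im}G^A\ge0,\qquad b\|G^Af\|_A^2\le|\langle f,G^Af\rangle|.\tag{2.1}$$
All constants below are uniform in $A$ and $z$.

**Lemma 2.1 (cone property).** *If $|G(x,y)|\ge b^4$, there are $x'\in\Lambda_2(x)$ and $y'\in\Lambda_2(y)$ with $x'_1>x_1$, $y'_1>y_1$ and $|G(x',y')|\ge b^{-4}|G(x,y)|$.*

*Proof.* The equation $KG\delta_y=\delta_y$ at the site $x+e_1$ gives $|G(x,y)|\le1+2b\max_{x'}|G(x',y)|$, where $x'$ ranges over the allowed sites. So some $x'$ has $|G(x',y)|\ge b^{-2}|G(x,y)|$. Repeat in the second variable. ∎

**Lemma 2.2.** *Let $A\subset A'$ with $B=A'\setminus A$ finite, and put $\Gamma(A,A')=3+4b\|1_BG^A1_B\|$. For all finite sets $X$ and $Y\supset B$,*
$$g^A(X)\le\Gamma(A,A')\,g^{A'}(X),\tag{2.2}$$
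$$g^{A'}(Y)\le g^A(Y)+8b|Y|\,g^A(Y)^2.\tag{2.3}$$

*Proof.* Write $G=G^A$, $G'=G^{A'}$ and $D=K^{A'}-K^A$. The matrix $D$ is diagonal and supported on $B$, where $|D_x|\le2b$ and $\operatorname{Im}D_x^{-1}\ge1/(8b)$.

We have $G=G'+G'(D+DGD)G'$, and $\|G'\delta_x\|_B^2\le|G'(x,x)|/b$ by (2.1). This gives (2.2).

We also have $G'=G-G1_B(D^{-1}+1_BG1_B)^{-1}1_BG$. The inverse on $\ell^2(B)$ has norm at most $8b$, because $\operatorname{Im}G\ge0$. This gives (2.3). ∎

For an integer $\ell$ put $T=b^{\sqrt\ell}$. A site $x$ is **$\ell$-good** if every function $u$ satisfies
$$|u(x)|\le T\max_{\Lambda_{\ell-1}(x)}|Ku|+T^{-20}\max_{\Lambda_\ell(x)}|u|.\tag{2.4}$$
Otherwise it is *bad*. This depends only on the potential in $\Lambda_{\ell-1}(x)$. If all sites of $\Lambda_{(k-1)\ell}(x)$ are good, iteration gives
$$|u(x)|\le2T\max_{\Lambda_{k\ell-1}(x)}|Ku|+T^{-20k}\max_{\Lambda_{k\ell}(x)}|u|.\tag{2.5}$$

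Let $\pi_\ell=\sup_{A,z}\mathbb P(0\text{ is }\ell\text{-bad})$. Among any $k(4\ell)^d$ sites there are $k$ whose boxes of radius $\ell-1$ are disjoint. Hence
$$\mathbb P\big(Y\text{ contains at least }k(4\ell)^d\text{ bad sites}\big)\le(|Y|\pi_\ell)^k.\tag{2.6}$$

Put $\gamma=6d+16$ and $\kappa=d\gamma^2+1$. Let $\ell_0=\ell_0(d,\rho)\ge500$ be large enough for the inequalities in Sections 3 and 4. It does not depend on $b$.

**Definition.** The interval $I$ is **regular** if $\pi_\ell\le\ell^{-\kappa}$ for some $\ell\ge\ell_0$.

We prove conclusions 1–4 for every regular interval. Section 9 checks regularity in cases (a)–(c).

## 3. Screening

**Proposition 3.1.** *Let $\ell\ge\ell_0$, let $\Omega\subset\mathbb Z^d$ satisfy $|\Omega|\le T$, and put $\Omega_k=\{x:\Lambda_{k\ell}(x)\subset\Omega\}$. For every fixed potential outside $\Omega$,*
$$\mathbb P\big(\text{all sites of }\Omega\text{ are }\ell\text{-good and }g(\Omega_{2k})\ge T^3\big)\le|\Omega|\exp\Big(-\frac{\rho k}{3\ell^d}\Big).$$

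*Proof.* If all sites of $\Omega$ are good, let $n_k$ be the number of singular values of $1_{\Omega_k}G1_{\Omega_k}$ that are at least $T^3$. Otherwise let $n_k=0$. Let $m_k$ be the maximum of $n_k$ over all values of the potential in $\Omega_k$.

These functions are upper semicontinuous, hence measurable. The number $m_k$ depends only on the potential outside $\Omega_k$, and $|\Omega|\ge m_0\ge m_1\ge\cdots$. The event in the proposition implies $m_{2k}\ge1$. It therefore suffices to prove
$$\mathbb E\,m_{k+2}\le\Big(1-\frac{\rho}{3\ell^d}\Big)\mathbb E\,m_k.\tag{3.1}$$
We write the proof for $k=0$. The general case only shifts the indices.

**Setup.** Fix the potential outside $\Omega_1$. Put $M=m_0$ and $S=\Omega_1\setminus(\Omega_2\cup A)$. For a potential $\omega$ on $S$, let $n(\omega)\le M$ be the value of $m_2$. Complete $\omega$ by maximizing values on $\Omega_2$, and call the resulting operators $K_\omega$ and $G_\omega$. If $n(\omega)>0$, all sites of $\Omega$ are good for $K_\omega$.

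Let $U_\omega$ be the image under $G_\omega$ of the span of the first $n(\omega)$ right singular vectors of $1_{\Omega_2}G_\omega1_{\Omega_2}$. It has dimension $n(\omega)$. For $u\in U_\omega$, the function $K_\omega u$ is supported in $\Omega_2$ and $\|K_\omega u\|\le T^{-3}\|u\|_{\Omega_2}$.

Write $[u]=\|u\|_{\Omega_1}$ and $\theta=T^{-19}$. By (2.4) and $|\Omega|\le T$,
$$\|u\|_{\Omega_2}\le T^{1/2}\big(T\|K_\omega u\|+T^{-20}[u]\big).$$
Together with (2.1), this gives
$$\|u\|_{\Omega_2},\ \|K_\omega u\|,\ \|u\|_A\le\theta[u]\qquad(u\in U_\omega).\tag{3.2}$$
In particular $[u]\le2\|u\|_S$.

Fix a reference potential $\omega^0$. Evaluate a basis of $U_{\omega^0}$ on $S$, and choose a maximal minor of largest modulus. By Cramer's rule we obtain a set $X^0\subset S$ of $n(\omega^0)$ sites and a basis $(u_x)_{x\in X^0}$, with $u_x(y)=\delta_{xy}$ on $X^0$ and $|u_x|\le1$ on $S$.

Split $S$ into its $\ell^d$ residue classes modulo $\ell$. Fix a class $\mathcal X$ for which $X=X^0\cap\mathcal X$ is nonempty, and let $U^0=\operatorname{span}\{u_x:x\in X\}$. Then
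$$[v]\le2T\|v\|_X\qquad(v\in U^0).\tag{3.3}$$

**Step 1.** *Let $\omega=\omega^0$ on $S\setminus\mathcal X$. Then there is a subspace $U'_\omega\subset U_\omega$ on which $[u]\le T^8\|u\|_X$, and whose restriction to $X$ has codimension at most $M-n(\omega)$ in $\mathbb C^X$.*

If $n(\omega)=0$, take $U'_\omega=0$ and use $|X|\le M$. Otherwise let $D=K_\omega-K_{\omega^0}$. It is diagonal, is supported on $\mathcal X\cup\Omega_2$, and has norm at most $2b$.

For $(v,u)\in U^0\oplus U_\omega$ put $w=v-u$. The function
$$K_\omega w=K_{\omega^0}v+Dv-K_\omega u$$
is supported in $\Omega_1$ and has norm at most $3b[v]+\theta[u]$. The matrix $1_{\Omega_0}G_\omega1_{\Omega_0}$ has at most $M$ singular values that are at least $T^3$. So there is a space of pairs $(v,u)$, of dimension at least $|X|+n(\omega)-M$, on which
$$\|w\|_{\Omega_0}\le T^3\big(3b[v]+\theta[u]\big).$$
Since $[u]\le[v]+\|w\|_{\Omega_0}$, both $\|w\|_{\Omega_0}$ and $[u]$ are at most $T^4[v]$ on this space.

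Let $x\in X$. It is the only site of $\mathcal X$ in $\Lambda_{\ell-1}(x)$. By (3.2), on that box
$$|K_{\omega^0}w|=|K_{\omega^0}v-K_\omega u+Du|\le2b|u(x)|+T^5\theta[v].$$
Since $x$ is good for $K_{\omega^0}$, we get $|w(x)|\le2bT|u(x)|+2T^{-13}[v]$. Therefore
$$\|v\|_X\le T^2\|u\|_X+T^{-12}[v].$$
By (3.3), $[v]\le T^4\|u\|_X$, and so $[u]\le T^8\|u\|_X$. In particular $(v,u)\mapsto u|_X$ is injective on our space of pairs. Take $U'_\omega$ to be the set of second components.

**Step 2.** *Let $\omega,\omega'$ both equal $\omega^0$ on $S\setminus\mathcal X$, and let them differ only on $X$. Then*
$$\#\{x\in X:|\omega_x-\omega'_x|\ge1/b\}\le(M-n(\omega))+(M-n(\omega')).\tag{3.4}$$

Let $u\in U'_\omega$ and $u'\in U'_{\omega'}$. Since the operators equal their transposes,
$$\sum_x\big((K_\omega-K_{\omega'})u\big)(x)\,u'(x)=\sum_x(K_\omega u)(x)\,u'(x)-\sum_xu(x)\,(K_{\omega'}u')(x).$$
The difference $K_\omega-K_{\omega'}$ is supported on $X\cup\Omega_2$, and the sums on the right run over $\Omega_2$. By (3.2) and Step 1,
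$$\Big|\sum_{x\in X}(\omega_x-\omega'_x)u(x)u'(x)\Big|\le3b\theta^2[u][u']\le\frac1{2b}\|u\|_X\|u'\|_X.$$
If a bilinear form has norm less than $1/b$ on a product of subspaces of codimensions $c$ and $c'$, then its matrix has at most $c+c'$ singular values that are at least $1/b$. This proves (3.4).

**Step 3.** Obtain $\omega$ from $\omega^0$ by resampling on $\mathcal X$, and obtain $\omega'$ from $\omega$ by resampling on $X$. Given $\omega^0$, these two potentials have the same law. Taking expectations in (3.4),
$$\rho\,|X^0\cap\mathcal X|\le2\,\mathbb E\big[M-n(\omega)\,\big|\,\omega=\omega^0\text{ on }S\setminus\mathcal X\big].$$
This also holds when $X^0\cap\mathcal X$ is empty. Sum over the classes, and then average over $\omega^0$. We get $\rho\,\mathbb En\le2\ell^d(M-\mathbb En)$, which implies (3.1). ∎

## 4. A conditional Wegner estimate

**Lemma 4.1.** *Suppose $\ell\ge\ell_0$ and $\pi_\ell\le\ell^{-\kappa}$. Put $R=\ell^{3d+7}$. For all $x,y$ and every fixed potential outside $\Lambda_R(\{x,y\})$,*
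$$\mathbb P\big(|G(x,y)|\ge b^R\big)\le2e^{-\ell}.$$

*Proof.* Let $Y=\Lambda_{R-\ell}(\{x,y\})$, so that $|Y|\le T$ and $|Y|\pi_\ell\le1/e$. By (2.6), the set $Z$ of bad sites in $Y$ has at most $\ell^{d+2}$ elements, except with probability $e^{-\ell}$.

For every deterministic $Z'\subset Y$ with at most $\ell^{d+2}$ elements, apply Proposition 3.1 to $\Omega=Y\setminus Z'$ with $k=\ell^{2d+3}$. The exceptional events have total probability at most
$$(|Y|+1)^{\ell^{d+2}}\,|Y|\,e^{-\rho\ell^{d+3}/3}\le e^{-\ell}.$$
So, except with probability $2e^{-\ell}$, we have $|Z|\le\ell^{d+2}$, and $|G(x',y')|<T^3$ whenever both $x'$ and $y'$ are farther than $2k\ell$ from $Z\cup Y^c$.

Suppose that this holds and that $|G(x,y)|\ge b^R$. Applying Lemma 2.1 repeatedly gives $\lfloor R/8\rfloor$ pairs $(x^j,y^j)$ in $\Lambda_{R/4}(\{x,y\})$ with $|G(x^j,y^j)|\ge b^{R/2}>T^3$. Each pair must therefore meet $\Lambda_{2k\ell}(Z)$.

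The first coordinates of $x^j$ and of $y^j$ strictly increase, while $\Lambda_{2k\ell}(Z)$ has at most $5\ell^{3d+6}$ distinct first coordinates. Hence $\lfloor R/8\rfloor\le10\ell^{3d+6}$, a contradiction. ∎

**Proposition 4.2.** *Let $I$ be regular and put $\zeta_0=1/(2\gamma)$. For all large $L$ we have $\pi_L\le\exp(-L^{\zeta_0})$. Moreover, for every fixed potential outside $\Lambda_L(\{x,y\})$,*
$$\mathbb P\big(|G(x,y)|\ge b^L\big)\le\exp(-L^{\zeta_0}).\tag{4.1}$$

*Proof.* Let $\ell$ and $R$ be as in Lemma 4.1, and let $\ell^\gamma\le L\le\ell^{\gamma^2}$. By (2.6) and Lemma 4.1, except with probability $3|\Lambda_L|e^{-\ell}$, the box $\Lambda_L$ has at most $\ell^{d+2}$ sites that are $\ell$-bad, and $|G(0,y)|\le b^R$ for all $y\in\Lambda_L$. We show that $0$ is then $L$-good.

Put $k=\lfloor L/\ell^{d+4}\rfloor$. By the pigeonhole principle there is $0\le r\le L-k\ell-1$ such that all sites with $r-k\ell\le|y|\le r+k\ell$ are $\ell$-good. Given $u$, put $F=\max_{\Lambda_{L-1}}|Ku|$ and $U=\max_{\Lambda_L}|u|$. By (2.5), $|u(y)|\le2TF+T^{-20k}U$ when $|y|\in\{r,r+1\}$. Applying $G$ to $K(1_{\Lambda_r}u)$ gives
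$$|u(0)|\le|\Lambda_L|\,b^R\big(F+2d(2TF+T^{-20k}U)\big)\le b^{2R}(F+b^{-20k}U).$$
Since $2R\le\sqrt L$ and $k\ge2\sqrt L$, this is (2.4) at scale $L$. Thus
$$\pi_L\le3|\Lambda_L|e^{-\ell}\le L^{-\kappa}.$$

By induction, $\pi_L\le L^{-\kappa}$ for every $L$ at least the $\gamma$-th power of the initial scale. For large $L$, both assertions follow from the last display and Lemma 4.1, with $\ell=\lfloor L^{1/\gamma}\rfloor$. ∎

## 5. Bounded fractional moments

From now on $I$ is regular. Constants may depend on $b$, $\rho$ and the initial scale.

**Theorem 5.1.** *There is $s\in(0,1)$ such that $\sup_{A,z,x,y}\mathbb E|G^A(x,y)|^s<\infty$.*

The idea is that a very large value of $G$ forces $G$ to be moderately large on some patch. By (2.2), making that patch absorbing loses only a bounded factor. By (4.1), the potential on the patch had to take an unlikely value. The patch may be far away, so we locate it through a hierarchy of scales.

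A *pair* is a set of one or two sites. Put $\beta=2d+10$. For a pair $p$ and real $t\ge1$, define
$$Y_t(p)=\bigcup_{x\in p}\{y:|y-x|\le t^\beta,\ y_1\ge x_1\},$$
$$\mathcal E_t^A(p)=\{g^A(p)\ge b^t,\ \ g^A(Y_t(p))\le b^{2t}\}.$$

For finite $Y$, let $[A,Y]=\{A':A\subset A'\subset A\cup Y\}$. A family $(\Phi^{A'})_{A'\in[A,Y]}$ of bounded nonnegative functions of the potential is **$\sigma$-tame** if

* $\Phi^{A'}$ does not depend on $V|_{A'}$, and
* $\Phi^{A'}\le\Gamma(A',A'')^\sigma\,\Phi^{A''}$ whenever $A'\subset A''$.

Put $\|\Phi\|=\max_{A'}\mathbb E\Phi^{A'}$. By (2.2), the family $g^{A'}(p)^\sigma$ is $\sigma$-tame.

Fix a large $t_0$. Define $\sigma(t)=1/t$ for $t_0\le t<t_0^2$, and $\sigma(t)=\sigma(\sqrt t)-t^{-3/4}$ for $t\ge t_0^2$. If $t=a^{2^j}$ with $t_0\le a<t_0^2$, then
$$\sigma(t)\ge a^{-1}-a^{-3/2}-a^{-3}-\cdots\ge s:=\frac1{2t_0^2}.$$

**Lemma 5.2.** *For all $t\ge t_0$, all $A$ and $p$, and every $\sigma(t)$-tame family on $[A,Y_t(p)]$,*
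$$\mathbb E\big[\Phi^A;\mathcal E_t^A(p)\big]\le t^{-5d\beta}\|\Phi\|.$$

*Proof.* Write $Y=Y_t(p)$, so that $|Y|\le Ct^{d\beta}$. We start with a general bound. Let $\Psi$ be $\sigma$-tame on $[A,Y]$. Let $\mathcal F$ be an event on which $g^{A'}(Y)\le b^{5t}$, and whose conditional probability given $V|_{Y^c}$ is at most $q$. On $\mathcal F$ we have $\Gamma(A',A\cup Y)\le b^{6t}$. Since $\Psi^{A\cup Y}$ depends only on $V|_{Y^c}$,
$$\mathbb E[\Psi^{A'};\mathcal F]\le b^{6t\sigma}q\,\|\Psi\|.\tag{5.1}$$

**Base case: $t_0\le t<t_0^2$.** Put $k=\lfloor t/6\rfloor$. On $\mathcal E_t^A(p)$, applying Lemma 2.1 $k$ times gives $x',y'$ with $|G^A(x',y')|\ge b^k$ and $\Lambda_k(\{x',y'\})\subset Y$. By (4.1), we may use (5.1) with $q=|Y|^2\exp(-k^{\zeta_0})$ and $\sigma=1/t$. The resulting factor $b^6q$ is at most $t^{-5d\beta}$ if $t_0$ is large.

**Inductive step.** Let $t\ge t_0^2$, and assume the lemma for $\tau=\sqrt t$. For $A'\in[A,Y]$, let $\mathcal C^{A'}$ be the event that $g^{A''}(Y)\le b^{5t}$ for every $A''\in[A',Y]$. It does not depend on $V|_{A'}$, and it increases with $A'$. By (2.3), $\mathcal E_t^A(p)\subset\mathcal C^A$.

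Put $\delta=t^{-3/4}$ and
$$\Psi^{A'}=\Phi^{A'}\,1_{\mathcal C^{A'}}\,\min\big(1,b^{-t}g^{A'}(p)\big)^\delta.$$
By (2.2), $\Psi$ is tame with exponent $\sigma(t)+\delta=\sigma(\tau)$. Also $\mathbb E[\Phi^A;\mathcal E_t^A(p)]\le\|\Psi\|$. It remains to bound $\|\Psi\|$.

Fix $A'\in[A,Y]$, and put $\ell=\lfloor\tau\rfloor$ and $k=\lceil t\rceil$. Let $Z$ be the set of sites $x$ with $\Lambda_\ell(x)\subset Y$ that are $\ell$-bad for $K^{A'}$. The event $\mathcal B=\{|Z|\ge k^2(4\ell)^d\}$ depends only on $V|_Y$. By (2.6) and Proposition 4.2, its probability is at most $e^{-t^2}$.

*Claim. On $\mathcal C^{A'}\setminus\mathcal B$, if $g^{A'}(p)\ge b^{t/2}$, then $\mathcal E_\tau^{A'}(p')$ holds for some pair $p'$ with $Y_\tau(p')\subset Y$.*

To prove the claim, start from $p_0=p$. Suppose that $g^{A'}(p_j)\ge b^\tau$ but $\mathcal E_\tau^{A'}(p_j)$ fails. Then some entry of $G^{A'}$ on $Y_\tau(p_j)$ exceeds $b^{2\tau}$ in modulus. Lemma 2.1, applied to that entry, gives $p_{j+1}=\{x',y'\}$ with $|G^{A'}(x',y')|\ge b^\tau$.

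The smallest first coordinate in $p_j$ strictly increases with $j$. Each site of $p_j$ lies within $j(t^{d+5}+2)$ of some $x\in p$ and has first coordinate at least $x_1+j$. So for $j\le t^{d+4}$ we have $Y_\tau(p_j)\subset Y$. If in addition $j\ge k\ell$, then $\Lambda_{k\ell}(p_j)\subset Y$.

For $j$ in this last range, both sites of $p_j$ lie within $k\ell$ of $Z$. Indeed, otherwise (2.5) and the symmetry of $G^{A'}$ would give
$$|G^{A'}(x',y')|\le2b^{\sqrt\ell}+b^{-20k}b^{5t}<b^\tau.$$
But $\Lambda_{k\ell}(Z)$ has only $O(t^{(d+7)/2})$ distinct first coordinates. The construction therefore stops at some $j\le t^{d+4}$, which proves the claim.

Now split $\mathbb E\Psi^{A'}$ into three parts: the event $g^{A'}(p)<b^{t/2}$, the event $\mathcal B\cap\mathcal C^{A'}$, and the events $\mathcal E_\tau^{A'}(p')$. Use (5.1) for the second part. For the third, apply the inductive hypothesis to $\Psi$ on $[A',Y_\tau(p')]\subset[A,Y]$. This gives
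$$\mathbb E\Psi^{A'}\le b^{-\delta t/2}\|\Phi\|+\big(b^{6t}e^{-t^2}+|Y|^2t^{-5d\beta/2}\big)\|\Psi\|.$$
The bracket is at most $1/2$. Maximizing over $A'$,
$$\|\Psi\|\le2b^{-t^{1/4}/2}\|\Phi\|\le t^{-5d\beta}\|\Phi\|.\qquad∎$$

*Proof of Theorem 5.1.* Fix $z$ and a pair $p$. Put $\Phi^A=g^A(p)^s$ and $M=\sup_A\mathbb E\Phi^A$. By (2.1), $M$ is finite.

Let $t_j=2^jt_0$, and suppose $g^A(p)\ge b^{t_0}$. Start from $p_0=p$. If $\mathcal E_{t_j}^A(p_j)$ fails, choose a pair $p_{j+1}\subset Y_{t_j}(p_j)$ with $g^A(p_{j+1})>b^{t_{j+1}}$. This process stops because $\|G^A\|\le1/\eta$. Also $p_j\subset\Lambda_{t_j^\beta}(p)$, which leaves at most $Ct_j^{2d\beta}$ possibilities for $p_j$.

The family $\Phi$ is $\sigma(t)$-tame for every $t$, so Lemma 5.2 gives
$$M\le b^{st_0}+CM\sum_{j\ge0}t_j^{-3d\beta}\le b^{st_0}+M/2.\qquad∎$$

**Conclusion 2** follows. For $E\in I$ and $A=\varnothing$,
$$N(E+\eta)-N(E-\eta)\le\mathbb E\min\big(1,2\eta|G(0,0)|\big)\le C\eta^s.$$

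## 6. Decay and localization

For $\Lambda=\Lambda_L(x)$, define
$$X_L(x)=\sum_{|y-x|\in\{L,L+1\}}|G^{A\cup\Lambda^c}(x,y)|,\qquad W_L(x)=\sum_{y\in\Lambda}|G^{A\cup\Lambda^c}(x,y)|.$$
Both depend only on $V|_\Lambda$. Applying $G^{A\cup\Lambda^c}$ to $K^{A\cup\Lambda^c}(1_\Lambda u)=K^A(1_\Lambda u)$ gives
$$|u(x)|\le W_L(x)\max_\Lambda|K^Au|+2d\,X_L(x)\max_{\Lambda_{L+1}(x)}|u|.\tag{6.1}$$
This also holds for functions $u$ with values in a Hilbert space.

**Lemma 6.1.** *There are $m,c>0$ and a sequence of scales with $L_{k+1}=2L_k+2$ such that*
$$\mathbb P\big(X_{L_k}(x)>e^{-mL_k}\big)\le\exp(-cL_k/\log L_k).$$

*Proof.* We use a decoupling in the style of [ASFH]. Put $a_k=\sup_{A,z}\mathbb EX_{L_k}^{s/(k+2)}$.

If $x$ is $L$-good for $K^{A\cup\Lambda^c}$, each term of $X_L(x)$ is at most $b^{-20\sqrt L}g^{A\cup\Lambda^c}(\Lambda_{L+1}(x))$. Proposition 4.2, Theorem 5.1 and Cauchy–Schwarz then show that $a_0$ tends to zero faster than any power of $L_0$.

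If $|x-y|\ge2L+2$, applying (6.1) in each variable gives, for any absorbing set,
$$|G(x,y)|\le4d^2X_L(x)X_L(y)\,g\big(\Lambda_{L+1}(\{x,y\})\big).$$
The factors $X_L(x)$ and $X_L(y)$ are independent. Apply this to each term of $X_{L_{k+1}}$, and use Hölder's inequality with exponents $\frac{k+3}{k+2}$ and $k+3$. By Theorem 5.1,
$$a_{k+1}\le L_k^C\,a_k^{2(k+2)/(k+3)}.$$
So $\alpha_k=(k+2)\log a_k$ satisfies $\alpha_{k+1}\le2\alpha_k+C(k+3)\log L_k$. For large $L_0$ this gives
$$2^{-k}\alpha_k\le\alpha_0+C\log L_0\le-1.$$
Since $L_k\le2^k(L_0+2)$, Markov's inequality finishes the proof. ∎

Let $n=|x-y|$ be large, and choose $L=L_k\in[n/9,n/3]$. From now on $A=\varnothing$.

**Conclusion 1**, with exponent $s/2$, follows. On the event $X_L(x)\le e^{-mL}$, apply (6.1) to $G\delta_y$ and use Theorem 5.1. On its complement, use Cauchy–Schwarz and Lemma 6.1. We rename $s/2$ as $s$.

To treat all energies at once we adapt an idea from [ETV].

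**Lemma 6.2.** *Let $\zeta<1$. With probability at least $1-Ce^{-n^\zeta}$, there is a Borel set $\mathcal R\subset I$ such that*
$$\|1_{I\setminus\mathcal R}(H)\delta_x\|+\|1_{\mathcal R}(H)\delta_y\|\le Ce^{-cn}.$$

*Proof.* Let $H_\Lambda$ be the restriction of $H$ to $\Lambda=\Lambda_L(x)$, and put $\phi_E=(H_\Lambda-E)^{-1}\delta_x$. Let $\mathcal R$ be the set of $E\in I$ such that $E$ is an eigenvalue of $H_\Lambda$, or $|\phi_E(w)|>2e^{-mL/4}$ for some $w$ with $|w-x|=L$. Each $\phi_E(w)$ is a rational function of $E$ of degree at most $|\Lambda|$. So $\mathcal R$ is a union of at most $L^C$ intervals, determined by $V|_\Lambda$.

*The first term.* In a spectral representation of $H$, the images $\hat\delta_w(E)$ of the basis vectors satisfy the eigenvalue equation in $w$, for almost every $E$. Hence, for $E\in I\setminus\mathcal R$,
$$\hat\delta_x(E)=\sum_{w\in\Lambda,\ w'\notin\Lambda,\ w\sim w'}\phi_E(w)\,\hat\delta_{w'}(E).$$
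This gives $\|1_{I\setminus\mathcal R}(H)\delta_x\|\le L^Ce^{-mL/4}$.

*The size of $\mathcal R$.* Fix $E\in I$ and take $\eta=e^{-mL/2}$. For $|w-x|=L$, extend $u=(H_\Lambda-z)^{-1}\delta_w$ by zero. Then $K^{\Lambda^c}u$ is bounded by $1/\eta$ and supported at distances $L$ and $L+1$ from $x$. So $|u(x)|\le X_L(x)/\eta$.

Suppose that $X_L(x)\le e^{-mL}$ and that $E$ has distance at least $e^{-mL/8}$ from the spectrum of $H_\Lambda$. The resolvent identity then gives $|\phi_E(w)|\le2e^{-mL/4}$. By Lemma 6.1 and Fubini's theorem,
$$\mathbb E|\mathcal R|\le C\exp(-cL/\log L).$$

*The second term.* Fix $\zeta<\zeta'<\zeta''<1$, and put $\eta'=\exp(-L^{\zeta''})$. By Markov's inequality we may assume $|\mathcal R|\le\eta'$. Condition on $V|_\Lambda$. For each interval $J$ of $\mathcal R$, take $z=E_J+i\eta'$ with $E_J\in J$. Choose a scale $L'=L_{k'}$ comparable to $L^{\zeta'}$.

Except with probability $L^C\exp(-cL'/\log L')$, we have $X_{L'}(w)\le e^{-mL'}$ and $W_{L'}(w)\le e^{L'}$ for all $J$ and all $w\in\Lambda_L(y)$. Here we use that the boxes $\Lambda_{L'}(w)$ are disjoint from $\Lambda$.

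The vector-valued function $u(w)=1_J(H)\delta_w$ satisfies $\|Ku(w)\|\le2\eta'\|u(w)\|$. By (6.1),
$$\|u(w)\|\le e^{-mL'/2}\max_{\Lambda_{L'+1}(w)}\|u\|\qquad(w\in\Lambda_L(y)).$$
Iterating gives $\|1_J(H)\delta_y\|\le e^{-mL/3}$. Sum over $J$. ∎

The left side in Lemma 6.2 bounds $|\langle\delta_x,f(H)1_I(H)\delta_y\rangle|$ for all $|f|\le1$. This proves the expectation bound in **conclusion 3**. By the RAGE theorem, that bound implies pure point spectrum in $I$ (see [AW, Chapter 7]).

By Borel–Cantelli, almost surely the conclusion of Lemma 6.2 holds for every $x$ and all but finitely many $y$. Let $P$ be the eigenprojection of an eigenvalue $E\in I$, and choose $x$ with $P\delta_x\ne0$. For all distant $y$ we must have $E\in\mathcal R$, and hence $\|P\delta_y\|\le Ce^{-c|x-y|}$. So the eigenfunctions decay exponentially, and $\operatorname{tr}P<\infty$. Theorem 2 then gives simplicity.

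## 7. Proof of Theorem 2

Let $U(\omega,E)$ be the real eigenspace at $E$ for the potential $\omega$. Suppose that $\omega$ and $\omega'$ differ exactly at $x$. For $u\in U(\omega,E)$ and $u'\in U(\omega',E)$, symmetry gives $(\omega_x-\omega'_x)u(x)u'(x)=0$. Therefore, if $U(\omega,E)$ does not vanish identically at $x$, then
$$U(\omega',E)=\{u\in U(\omega,E):u(x)=0\}.\tag{7.1}$$

Consider pairs $\xi=(\omega,E)$ with $U(\xi)\ne0$. Let $\mathfrak m$ be the measure on these pairs given by $\mathbb P(d\omega)$ times counting measure in $E$. It is well defined because eigenvalues and eigenprojections $P_\xi$ can be enumerated measurably [GoK].

Number the sites $1,2,\dots$, and fix $r$. Let $x(\xi)$ be the first site after $r$ at which $U(\xi)$ does not vanish. It exists because $H$ has no finitely supported eigenfunctions. (Use the equation at $x+e_1$, where $x$ is a site of the support with largest first coordinate.)

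Define a sub-Markov kernel $\Pi$ as follows. Resample the potential at $x(\xi)$ and keep $E$. Discard the outcome if the potential is unchanged or if $E$ is no longer an eigenvalue. We first show that $\mathfrak m\Pi$ has a density with a weighted $L^2$ bound that is uniform in $r$.

**The density.** Call a site $y>r$ a *predecessor* of $\xi=(\omega,E)$ if, for some $v\ne\omega_y$, changing $\omega_y$ to $v$ produces a pair $\xi^y$ with $x(\xi^y)=y$. By (7.1), $v$ is unique. Put $q_y(\xi)=\mu(\{v\})$ for predecessors and $q_y(\xi)=0$ otherwise. Exchanging the old and new values of the resampled variable gives, for $F\ge0$,
$$\iint F(\xi,\xi')\,\Pi(\xi,d\xi')\,\mathfrak m(d\xi)=\int\sum_yq_y(\xi)\,F(\xi^y,\xi)\,\mathfrak m(d\xi).\tag{7.2}$$
In particular $\mathfrak m\Pi=n\,\mathfrak m$, where $n=\sum_yq_y$.

Suppose $y<y'$ are both predecessors of $\xi$. Take $u\in U(\xi^y)$ with $u(y)\ne0$, and $u'\in U(\xi^{y'})$ with $u'(y')\ne0$. Then
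$$(H_\omega-E)u=c\,\delta_y,\qquad(H_\omega-E)u'=c'\delta_{y'},\qquad cc'\ne0.$$
Since $r<y<y'$, we have $u'(y)=0$. Symmetry gives $c'u(y')=cu'(y)=0$.

So $u$ remains an eigenfunction when both changes are made. By (7.1), the eigenspace after both changes is $U(\xi^{y'})+\mathbb Ru$. Its first non-vanishing site after $r$ is $y$. Thus $q_y(\xi^{y'})=q_y(\xi)$.

By (7.2), the density of $\mathfrak m\Pi^2$ is
$$\sum_{y'}q_{y'}(\xi)\,n(\xi^{y'})\ge\sum_{y<y'}q_y(\xi)q_{y'}(\xi).$$
Hence $n^2\mathfrak m\le\mathfrak m\Pi+2\mathfrak m\Pi^2$.

Let $Q$ be an orthogonal projection of finite rank $k\ge2$, and put $h(\xi)=\operatorname{tr}(QP_\xi)$. Then $\sum_Eh(\omega,E)\le k$, and $\Pi h\le h$ by (7.1). Therefore
$$\int n^2h\,d\mathfrak m\le3k.\tag{7.3}$$

**Conclusion.** Let $\mathcal A$ be the event that some eigenprojection $P_\xi$ satisfies $\|P_\xi-Q\|<1/4$. Such a projection has rank $k$. By separability, it suffices to prove $\mathbb P(\mathcal A)=0$ for each $Q$.

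Let $p_*<1$ be the largest mass of an atom of $\mu$, with $p_*=0$ if there is none. For such a $\xi$, the measure $\Pi(\xi,\cdot)$ has mass at least $1-p_*$. Each outcome $\xi'=(\omega',E)$ has $U(\xi')\subset U(\xi)$ of dimension $k-1\ge1$. A unit vector $u\in U(\xi')$ has $\|Qu\|>3/4$, so $h(\xi')\ge1/2$.

Moreover $\omega'\notin\mathcal A$. Indeed, an eigenprojection of $H_{\omega'}$ within $1/4$ of $Q$ could not annihilate $u$. It would then equal $P_{\xi'}$, which has the wrong rank.

Let $\mathcal C$ be any event that depends only on the first $r$ sites. The kernel $\Pi$ does not change these sites. By (7.3) and Cauchy–Schwarz,
$$(1-p_*)\,\mathbb P(\mathcal A\cap\mathcal C)\le2\int_{\{\omega\in\mathcal C\setminus\mathcal A\}}nh\,d\mathfrak m\le2k\sqrt{3\,\mathbb P(\mathcal C\setminus\mathcal A)}.$$
As $r\to\infty$, we can choose $\mathcal C$ with $\mathbb P(\mathcal A\triangle\mathcal C)\to0$. Hence $\mathbb P(\mathcal A)=0$. ∎

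## 8. Poisson statistics

Let $\nu_x$ be the spectral measure of $H$ at $\delta_x$, and write $f(H)_{xx}=\int f\,d\nu_x$. We have $\mathbb E\nu_x=dN$, and $N$ maps $dN$ to Lebesgue measure on $[0,1]$.

**Lemma 8.1 (locality).** *Let $f$ be a real function supported in $I$, with sup norm and $s$-Hölder constant at most $r^C$. Let $H'$ be either $H_{\Lambda_r(x)}$, or a torus operator of side greater than $2r+2$ whose potential agrees with $V$ on $\Lambda_r(x)$. Then $\mathbb E|f(H)_{xx}-f(H')_{xx}|$ tends to zero faster than any power of $r$.*

*Proof.* Put $\eta=\exp(-r^{1/4})$. Convolution with the Poisson kernel of width $\eta$ changes $f$ by at most $Cr^C\eta^s$. So it suffices to compare the diagonal Green's functions at $z=E+i\eta$, for $E\in I$. Applying $H'-z$ to $1_{\Lambda_{r-1}(x)}G\delta_x$ gives
$$|G(x,x)-(H'-z)^{-1}(x,x)|\le\frac{2d}\eta\sum_{|y-x|\in\{r-1,r\}}|G(x,y)|.$$
Since $|G|\le\eta^{-1}|G|^s$, conclusion 1 bounds the expectation by $Cr^d\eta^{-2}e^{-\sqrt r}$. ∎

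Fix a compact interval $I'$ in the interior of $N(I)$. Let $\mathbb Q$ be the measure $\mathbb P(d\omega)\,\nu_0(dE)$ restricted to $\{N(E)\in I'\}$. Define
$$\Xi_\ell(\omega,E)=\sum_{|y|>\sqrt\ell}\nu_y(\{E\})+\sum_{|y|\le\ell}\nu_y\big\{E'\ne E:|N(E')-N(E)|\le\ell^{-d-1}\big\}.$$
The first sum measures the tail of the eigenfunction at $E$. The second measures other eigenvalues that are close to $E$ both in space and in unfolded energy.

**Lemma 8.2.** *As $\ell\to\infty$, $\Xi_\ell\to0$ $\mathbb Q$-almost everywhere.*

*Proof.* By conclusion 3, $\sum_y\nu_y(\{E\})=1$ almost everywhere. So the first sum tends to zero.

For the second, take $|y|$ large and put $\epsilon=|y|^{-d-1}$. Let $(t_j)$ be an $\epsilon$-net in $I'$ with $O(1/\epsilon)$ points. Put $f_j=\chi((N-t_j)/\epsilon)$, where $\chi$ is smooth and $1_{[-2,2]}\le\chi\le1_{[-3,3]}$.

By conclusion 2, Lemma 8.1 applies to $f_j$ with $r=\lfloor|y|/3\rfloor$. The local approximations to $f_j(H)_{00}$ and $f_j(H)_{yy}$ are independent, and each has mean $O(\epsilon)$. Therefore
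$$\int\nu_y\big\{E':|N(E')-N(E)|\le|y|^{-d-1}\big\}\,d\mathbb Q\le\sum_j\mathbb E\big[f_j(H)_{00}f_j(H)_{yy}\big]\le C|y|^{-d-1}.$$
So the integrands are summable in $y$, almost everywhere. They dominate the terms of the second sum in $\Xi_\ell$.

Each of those terms tends to zero unless $N(E)$ is a value that $N$ takes on a nontrivial interval. There are only countably many such values, so this exception is $\mathbb Q$-null. Dominated convergence finishes the proof. ∎

*Proof of conclusion 4.* Let $h_k(t)$ be the $\mathbb Q$-conditional expectation of $\sup_{\ell\ge k}\min(1,\Xi_\ell)$ given $N(E)=t$. By Lemma 8.2, $h_k\downarrow0$ almost everywhere. Fix an interior point $t$ of $I'$ that is a Lebesgue point of every $h_k$ and has $h_k(t)\to0$. Almost every $t\in I'$ has these properties. Since $I'$ is arbitrary, it suffices to treat energies $E_0$ with $N(E_0)=t$.

Let $\varphi\ge0$ be smooth and compactly supported. Put $f=\varphi(L^d(N-t))$ and $\ell=\lfloor L^{1/4}\rfloor$. Then $\int f\,dN=O(L^{-d})$. By the choice of $t$,
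$$\int f(E)\min(1,\Xi_\ell)\,d\mathbb Q=o(L^{-d}).\tag{8.1}$$

For a cube $B$ of side $\ell$, put $Y_B=\sum_{x\in B}f(H)_{xx}$. Suppose that $\Lambda_{\sqrt\ell}\subset B$, and that $E$ is an eigenvalue with $f(E)\ne0$. Since $E$ is simple and $L^{-d}=o(\ell^{-d-1})$, for large $L$ we have
$$|Y_B-f(E)|\le\|\varphi\|_\infty\,\Xi_\ell(\omega,E).\tag{8.2}$$

The function $\psi(a)=(1-e^{-a})/a$ is bounded and Lipschitz on $[0,\infty)$, and
$$1-e^{-Y_B}=\sum_{x\in B}\int f(E)\,\psi(Y_B)\,\nu_x(dE).$$
Replace $\psi(Y_B)$ by $\psi(f(E))$. For each $x$ with $\Lambda_{\sqrt\ell}(x)\subset B$, the expected error is $o(L^{-d})$, by (8.1), (8.2) and translation invariance. Each of the other $o(|B|)$ sites contributes $O(L^{-d})$. Hence
$$\mathbb E\big(1-e^{-Y_B}\big)=\frac{|B|}{L^d}\Big(\int_{\mathbb R}(1-e^{-\varphi})+o(1)\Big).\tag{8.3}$$

Pack the torus with cubes of side $\ell$ at mutual distance at least $3\sqrt\ell$, leaving $o(L^d)$ sites uncovered. Apply Lemma 8.1 with $r=\lfloor\sqrt\ell\rfloor$. The uncovered sites contribute $o(1)$ to $\mathbb E\operatorname{tr}f(H_L)$.

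At a covered site, replace $f(H_L)_{xx}$ by $f(H_{\Lambda_r(x)})_{xx}$. The total error is $o(1)$ in $L^1$. The resulting sums over different cubes are independent, and each satisfies (8.3), again by Lemma 8.1. Therefore
$$\mathbb E\,e^{-\operatorname{tr}f(H_L)}\longrightarrow\exp\Big(-\int_{\mathbb R}(1-e^{-\varphi})\Big).$$
This is the Laplace functional of the Poisson process of intensity one. ∎

## 9. Regularity in cases (a)–(c)

**(a)** Replacing $(V,z)$ by $(-V,-\bar z)$ turns $K^A$ into $-\overline{K^A}$, up to conjugation by $(-1)^{x_1+\dots+x_d}$. So it suffices to treat an edge $E_*$ with no spectrum immediately to its left.

Then $v=E_*+2d$ lies in $\operatorname{supp}\mu$. Choose $\delta\in(0,1)$ such that $\operatorname{supp}\mu$ misses $(v-4d-\delta,v)$ and $\mathbb P(|V_0-v|\ge\delta)>0$. Fix $b$ and $\rho$ for the interval $[E_*,E_*+1]$.

For large $\ell$, put $k=\lceil\log^2\ell\rceil$, $\epsilon=\delta/(4dk^{d+1})$ and $I=[E_*,E_*+\epsilon]$. Tile $\mathbb Z^d$ by cubes of side $k$, and let $\mathcal M=\{x:|V_x-v|\ge\delta\}$. With probability at least $1-\ell^{-\kappa}$, every cube that meets $\Lambda=\Lambda_{\ell-1}$ also meets $\mathcal M$. Join each site to $\mathcal M$ by a shortest path inside its cube. For $w$ supported in $\Lambda$, Cauchy–Schwarz gives
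$$\|w\|^2\le2k^d\|w\|_{\mathcal M}^2+2dk^{d+1}\|\nabla w\|^2.\tag{9.1}$$

Let $u$ be supported in $\Lambda$. Write $u=u_++u_-$, where $u_-$ is the part of $u$ on $\{x\notin A:V_x<v\}$. In the following expression the cross terms cancel, and (9.1) gives
$$\operatorname{Re}\langle u_+-u_-,Ku\rangle+b\|u\|_A^2\ \ge\ \|\nabla u_+\|^2+\delta\|u_+\|_{\mathcal M}^2-\epsilon\|u_+\|^2+\delta\|u_-\|^2\ \ge\ \epsilon\|u\|^2.$$
Since $b\|u\|_A^2\le|\langle u,Ku\rangle|$, the restriction $K_\Lambda$ satisfies $\|K_\Lambda^{-1}\|\le2/\epsilon$.

Conjugation by $\exp(\epsilon|x|/(16d))$ changes $K_\Lambda$ by at most $\epsilon/4$ in norm. Hence
$$|K_\Lambda^{-1}(0,y)|\le\frac4\epsilon\,e^{-\epsilon|y|/(16d)}.$$
As $1/\epsilon$ is only a power of $\log\ell$, the origin is $\ell$-good when $\ell$ is large.

**(b)** Let $\ell=\ell_0(d,1/4)$ and $p_0=\ell^{-\kappa}/(2|\Lambda_\ell|)$. For large $\lambda$ we may take $b=3\lambda$ and $\rho=1/4$. By compactness, there is $\delta\in(0,1)$ such that every interval of length $2\delta$ has $\mu_0$-mass at most $2p_0$.

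So with probability at least $1-\ell^{-\kappa}$, all diagonal entries of $K$ in $\Lambda_\ell$ have modulus at least $\delta\lambda$. For $x\in\Lambda_\ell$ we then have
$$|u(x)|\le(\delta\lambda)^{-1}\Big(|Ku(x)|+2d\max_{\Lambda_1(x)}|u|\Big).$$
Iterate $\ell$ times. Since $\ell>20\sqrt\ell$, this gives (2.4) at the origin for large $\lambda$.

**(c)** For large $\lambda$ we may take $b=3\lambda$, with $\rho$ depending only on $\mu_0$. The diameter of a subcritical percolation cluster has an exponential tail [AB]. So we can fix a large $\ell\ge\ell_0$ such that, with probability at least $1-\ell^{-\kappa}$, every cluster of $\{x:v_x=a\}$ that meets $\Lambda_\ell$ has diameter at most $\ell^{1/4}$.

Let $F$ be the finite set of eigenvalues of minus the adjacency matrix on subsets of $\mathbb Z^d$ of diameter at most $\ell^{1/4}$. On each cluster of $\{v_x=a\}\setminus A$ that meets $\Lambda_\ell$, the restriction of $K$ has an inverse of norm at most $\lambda^{1/2}$. Outside $\{v_x=a\}\setminus A$, the diagonal entries of $K$ have modulus at least $c\lambda$. Hence, for $x\in\Lambda_\ell$,
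$$|u(x)|\le C\lambda^{1/2}\max|Ku|+C\lambda^{-1/2}\max|u|,$$
where both maxima are over $\Lambda_{\ell^{1/4}+2}(x)$ and $C$ does not depend on $\lambda$. Iterate $\lfloor\ell^{3/4}/2\rfloor$ times. This number exceeds $40\sqrt\ell$, so we obtain (2.4) at the origin for large $\lambda$.

This completes the proof of Theorem 1. ∎
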